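# Hyperbolic 3-manifolds with taut foliations but no ℝ-covered foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brittenham–Naimi–Roberts and Calegari asked whether a hyperbolic 3-manifold with a taut foliation must have an ℝ-covered foliation. We show that it need not. Surgery on the figure-eight knot with slope $r\in\mathbb Q$ yields a manifold with an ℝ-covered foliation if and only if $r\in\mathbb Z$ or $|r|<1$. For every other $r$, all taut foliations have two-sided branching. For co-orientable foliations, the same classification holds for the fillings of every hyperbolic once-punctured torus bundle of positive trace. The obstruction starts from generalized torsion created by Dehn filling.

## 1. Introduction

A taut foliation of a closed 3-manifold is *ℝ-covered* if the leaf space of its lift to the universal cover is a line. Otherwise the leaf space branches, in one direction or in both.

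**Question.** Does every closed hyperbolic 3-manifold with a taut foliation have an ℝ-covered foliation?

This was asked by Brittenham, Naimi and Roberts [BNR, p. 466], by Brittenham [Br, Question 6], and, for atoroidal manifolds, by Calegari [C2, Question 8.3]. Zhao [Z2] records it as open in 2026. It bears on the L-space conjecture, because a co-orientable ℝ-covered foliation makes the fundamental group left-orderable. A foliation with one-sided branching does so too [Z1].

**Previous results.** Brittenham [Br] found graph manifolds with taut foliations but no ℝ-covered ones. His proof depends on an incompressible torus. In the positive direction, Fenley [F1] produced ℝ-covered foliations on all integral surgeries on the figure-eight knot. Zhao [Z2] produced them on intervals of fillings of pseudo-Anosov mapping tori whose monodromy reverses a co-orientation of the invariant foliations. For several cusped manifolds, his intervals include every filling that has a co-orientable taut foliation.

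**Results.** Let $A\in SL_2(\mathbb Z)$ have trace greater than $2$. Let $\Sigma$ be the torus $\mathbb R^2/\mathbb Z^2$ with the origin replaced by its circle of directions, and put
$$X_A=(\Sigma\times\mathbb R)/\big((p,z)\sim(Ap,z+1)\big).$$
Let $\lambda$ be $\partial\Sigma$, oriented counterclockwise about the origin. Let $\mu$ be the upward-oriented curve covered by $\{\theta_0\}\times\mathbb R$, where $\theta_0\in\partial\Sigma$ is an eigendirection of $A$. For $r=m/n$ in lowest terms with $n\ge1$, let $M_A(r)$ be the Dehn filling along $\mu^m\lambda^n$.

Every $M_A(r)$ has a co-orientable taut foliation, by Gabai and Roberts [G, R], and left-orderable fundamental group, by Zung [Zu]. For fixed $A$, all but finitely many are hyperbolic, by Thurston.

**Theorem.** *Let $\operatorname{tr}A>2$ and $r\in\mathbb Q$.*

*(a) If $r\in\mathbb Z$ or $|r|<1$, then $M_A(r)$ has a co-orientable ℝ-covered taut foliation.*

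*(b) If $r\notin\mathbb Z$ and $|r|>1$, then every co-orientable taut foliation of $M_A(r)$ has two-sided branching. If $\operatorname{tr}A$ is odd, this holds for every taut foliation.*

The integral case of (a) is Fenley's. We prove (b) and the rest of (a).

For $A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, the manifold $X_A$ is the exterior of the figure-eight knot $K$, with meridian $\mu$ and longitude $\lambda$. All non-integral surgeries on $K$ are hyperbolic [T]. An ℝ-covered foliation of a hyperbolic manifold is automatically taut [Br, Corollary 4]. Hence the Question has a negative answer.

**Corollary.** *For $r\in\mathbb Q$, the surgery $K(r)$ has an ℝ-covered foliation if and only if $r\in\mathbb Z$ or $|r|<1$. For every other $r$, such as $3/2$, it is a closed hyperbolic manifold with a taut foliation and left-orderable fundamental group, but with no ℝ-covered foliation and no taut foliation with one-sided branching.*

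**Method.** The starting point is an idea of Ito, Motegi and Teragaito [IMT]: a filling relation can close up a product of conjugates of a peripheral element, making that element generalized torsion. They show this for the meridian in $K(m/n)$ when $|m|\ge2n-1$. We prove a version for the core of the filling, for every $A$, in the sharp range $|r|\ge1$ (§3).

If a foliation does not branch on both sides, this forces the core to fix a leaf (§4). A fixed leaf in turn produces a wall with $2n$ prongs, which obstructs the foliation unless $n=1$ (§5). Part (a) is an explicit construction (§6).

## 2. Preliminaries

### Leaf spaces

Foliations need only be $C^0$. *Taut* means that every leaf meets a closed transversal and that no leaf is a sphere or projective plane.

Let $M$ be a closed orientable 3-manifold with a taut foliation, and let $G=\pi_1M$. By the theorems of Novikov and Palmeira ([P]; see also [CC]), the lifted foliation of $\widetilde M$ is homeomorphic to the product of $\mathbb R$ with a foliation of the plane by lines. We use the following consequences.

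- $M$ is aspherical, and the lifted leaves are properly embedded planes.
- The leaf space $\Lambda$ is a simply connected, possibly non-Hausdorff 1-manifold.
- Under the projection $\pi:\widetilde M\to\Lambda$, the preimage of an open interval is contractible.

The group $G$ has no global fixed point in $\Lambda$. Otherwise it would act freely and properly on a plane, whereas $H_3(G)=\mathbb Z$.

Orient $\Lambda$, and write $x<y$ if a positively oriented embedded arc runs from $x$ to $y$. This is a strict partial order, and it is an open relation. The foliation has *at most one-sided branching* if, for one of the two orientations, every set $\Lambda_{>x}$ is totally ordered. Otherwise it has *two-sided branching*.

In the first case we always use such an orientation. Each $\Lambda_{>x}$ is then an open interval. Any two points have a common upper bound, because having one is an equivalence relation with open classes. If both orientations qualify, then $\Lambda\cong\mathbb R$. So $G$ can reverse the orientation only in the ℝ-covered case.

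### A flat model

Conjugating $A$ in $GL_2(\mathbb Z)$ changes at most the sign of $r$. So in §§2–5 we may assume that all entries of $A$ are positive.

Let $E$ be the universal cover of $\mathbb R^2\setminus\mathbb Z^2$, with its flat metric, and let $D$ be its completion. The added points are *cone points*. The integer grid divides $D$ into unit *squares*, whose sides are horizontal and vertical *edges*. A *segment* is a straight segment in $D$ with no cone point in its interior. An oriented segment has a vector in $\mathbb R^2$.

A segment whose vector has both coordinates nonzero passes through a sequence of squares, by horizontal and vertical steps whose signs are those of the vector. Following the corners of these squares gives the following fact.

**(S)** If such a segment joins two cone points and has vector $(p,q)$, then its ends are joined by an edge path with $|p|$ horizontal and $|q|$ vertical steps, having the signs of $p$ and $q$ respectively.

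The group $\Gamma=\pi_1X_A$ is the group of all lifts to $E$ of the maps $z\mapsto A^kz+u$, with $k\in\mathbb Z$ and $u\in\mathbb Z^2$. It acts on $D$. The fibre group $F$, given by $k=0$, acts simply transitively on squares.

Fix a square $Q_0$ with lower left corner $v_0$. Let $a,b\in F$ carry $Q_0$ to its right and upper neighbours. They generate $F$. The stabilizer of $v_0$ is $P=\langle\mu,\lambda\rangle$. Here $\mu$ is the lift of $A$ that preserves every eigenray at $v_0$, and $\lambda$ is the counterclockwise rotation through $2\pi$ about $v_0$. Reading off the four squares around $v_0$ gives
$$\lambda=a^{-1}b^{-1}ab.$$

Let $N$ be the normal closure of $\mu^m\lambda^n$ in $\Gamma$. Then $\pi_1M_A(m/n)=\Gamma/N$.

**Lemma 1.** *There are possibly empty positive words $U,V$ in $a,b$ such that*
$$\mu a\mu^{-1}=Uba,\qquad \mu b\mu^{-1}=Vab.$$

*Proof.* Take $z\in Q_0$ on the expanding eigenray, very close to $v_0$. Apply $\mu$ to the horizontal segment from $z$ to $az$. The image runs from $\mu z\in Q_0$ to $(\mu a\mu^{-1})\mu z$. Its vector $A(1,0)$ has positive coordinates, so its grid crossings spell $\mu a\mu^{-1}$ as a positive word.

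This segment ends on an expanding eigenray, very near the lower left corner of a square. Since $\det A=1$, its slope is smaller than that of the eigenray. Its last two crossings are therefore upward and then rightward, so the word ends in $ba$.

The vector $A(0,1)$ has larger slope than the eigenray. So the same argument shows that the word for $\mu b\mu^{-1}$ ends in $ab$. ∎

## 3. Generalized torsion

Let $G=\Gamma/N$ with $m\ne0$. The image of $P$ in $G$ is generated by the core $\delta$ of the filling. We orient the core so that $\lambda=\delta^{|m|}$ and $\mu=\delta^{\pm n}$.

**Proposition 2.** *If $|m|\ge n$, then some non-empty product of conjugates of $\delta$ is trivial in $G$.*

*Proof.* Suppose not. Write $g\prec g'$ when $g^{-1}g'$ is such a product. This is a strict partial order on $G$, invariant under left and right multiplication. We have $\lambda\succ1$, so
$$a^{-1}ba=b\lambda^{-1}\prec b,\qquad b^{-1}ab=a\lambda\succ a.\tag{1}$$
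Since $|m|\ge n$, either $1\prec\mu\preceq\lambda$ or $1\prec\mu^{-1}\preceq\lambda$.

In the first case, put $W=\mu a\mu^{-1}a^{-1}=Ub$. Applying (1) letter by letter gives
$$a^{-1}Wa\preceq W\lambda^{-1}.\tag{2}$$
Now $W=\mu\,(a\mu^{-1}a^{-1})\prec\mu\preceq\lambda$. So (2) gives $a^{-1}Wa\prec1$, and hence $W\prec1$. A second use of (2) gives $a^{-1}Wa\prec\lambda^{-1}\preceq\mu^{-1}$. But $a^{-1}Wa=(a^{-1}\mu a)\mu^{-1}\succ\mu^{-1}$, a contradiction.

In the second case, put $W=\mu b\mu^{-1}b^{-1}=Va$. By (1), $b^{-1}Wb\succeq W\lambda$. Now $W\succ\mu\succeq\lambda^{-1}$, so $b^{-1}Wb\succ1$ and $W\succ1$. Hence $b^{-1}Wb\succ\lambda\succeq\mu^{-1}$. But $b^{-1}Wb=(b^{-1}\mu b)\mu^{-1}\prec\mu^{-1}$, again a contradiction. ∎

## 4. Two lemmas on leaf spaces

In this section $M$ is any closed orientable 3-manifold with a co-oriented taut foliation that has at most one-sided branching, and $G=\pi_1M$.

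**Lemma 3.** *Suppose that a non-empty product of conjugates of $\delta\in G$ is trivial, and let $a,b\in G$. Then $\delta$ fixes a point $x_0\in\Lambda$ that is comparable with $ax_0$ and with $bx_0$.*

*Proof.* Say that a property holds *eventually* if it holds on some $\Lambda_{>y}$. Because common upper bounds exist, finitely many such properties eventually hold together.

For each $g\in G$, the points $x$ and $gx$ are eventually comparable: both lie in $\Lambda_{>y}$ once $x$ is above $y$ and $g^{-1}y$. So there is an interval $J=\Lambda_{>y}$ on which $x$ is comparable with $\delta x$, $ax$ and $bx$.

Suppose that $\delta$ has no fixed point in $J$. By connectedness, $\delta$ or $\delta^{-1}$ moves every point of $J$ up. The property "$gx>x$ eventually" is preserved by conjugation and by products, and it fails for $g=1$. This contradicts the hypothesis, which also holds for $\delta^{-1}$ by taking inverses. ∎

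The next lemma was suggested by the regulating flows of Calegari and Fenley [C1, C3, F2]. A degree argument lets us do without those flows.

**Lemma 4.** *Fix a finite generating set of $G$, and let $g\ne1$ fix $x_0\in\Lambda$. Call an integer $k$* low *if the Cayley graph contains an edge path*
$$w_0,w_1,\dots,w_l=g^kw_0\qquad\text{with } w_ix_0<x_0\text{ for all }i.$$
*Then $1$ is a sum of low integers.*

*Proof.* Triangulate $M$ and lift the triangulation. Choose an equivariant map $\iota$ from the 1-skeleton of $\widetilde M$ to the Cayley graph, taking vertices to vertices and edges to edge paths.

For each closed simplex $\sigma$, choose $x_\sigma\in\Lambda$ equivariantly so that:

1. $x_\sigma>wx_0$ for every vertex $w$ in the $\iota$-image of the 1-skeleton of $\sigma$;
2. $x_\tau\ge x_\sigma$ whenever $\tau$ is a face of $\sigma$.

This is possible by downward induction on dimension, since $G$ acts freely on simplices and finite sets have upper bounds.

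The open sets $O_\sigma=\pi^{-1}(\Lambda_{>x_\sigma})$ are contractible, and $O_\tau\subset O_\sigma$ when $\tau$ is a face of $\sigma$. Induction over the skeleta gives an equivariant map $\Psi:\widetilde M\to\widetilde M$ with
$$\Psi(\sigma)\subset O_\sigma\quad\text{for every }\sigma.\tag{3}$$
Since $\widetilde M$ is contractible, $\Psi$ is equivariantly homotopic to the identity.

Put $M_g=\widetilde M/\langle g\rangle$. As $G$ is torsion-free, $\pi_1M_g\cong\mathbb Z$. The set $\pi^{-1}(\Lambda_{<x_0})$ is open, connected and $g$-invariant. Its image in $M_g$ therefore contains a smooth embedded loop $c$ representing $g$.

Perturb the self-map of $M$ induced by $\Psi$ so that it is smooth and transverse to the immersion $c\to M$. A small perturbation preserves (3). The induced map $\Psi_g:M_g\to M_g$ is then transverse to $c$. It is homotopic to the identity by a homotopy with tracks of bounded diameter, so it is proper and has degree one.

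Consequently $\Psi_g^{-1}(c)$ is a finite union of oriented circles $c_j$, which map to $c$ with degrees $k_j$ satisfying $\sum k_j=1$. Since $\Psi_g$ induces the identity on $\pi_1$, the circle $c_j$ lifts to a path in $\widetilde M$ from some point $z$ to $g^{k_j}z$.

If this path meets $\sigma$ at a point $y$, then (3) gives $x_\sigma<\pi\Psi(y)<x_0$. The closed simplices that meet the path form a connected subcomplex, which contains some vertex together with its $g^{k_j}$-translate. Join these two vertices in the 1-skeleton of the subcomplex and apply $\iota$. By condition 1, the resulting path shows that $k_j$ is low. ∎

## 5. The obstruction

We return to $G=\Gamma/N=\pi_1M_A(m/n)$, with generating set $\{a,b,\mu\}$.

**Proposition 5.** *Let $G$ act on a partially ordered set $\Lambda$, with $a,b$ preserving the order and $\mu$ preserving or reversing it. Let $x_0$ be fixed by $\mu$ and $\lambda$ but not by $G$, and let it be comparable with $ax_0$ and with $bx_0$. Then:*

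*(i) $\mu$ preserves the order.*

*(ii) If $n\ge2$, then $\lambda\neq1$ in $G$.*

*(iii) If $w_0,\dots,w_l=\lambda^kw_0$ is an edge path in the Cayley graph with $w_ix_0<x_0$ for all $i$, then $n$ divides $k$.*

*Proof.* Define the *height* of a cone point by $h(gv_0)=gx_0$ for $g\in\Gamma$. This is well defined and equivariant.

**Step 1: heights on the grid.** (Compare the sign arguments in [RSS].) The group $F$ is transitive on horizontal edges, and one of these joins $v_0$ to $av_0$. So, from left to right, $h$ strictly increases along all horizontal edges, strictly decreases along all of them, or is constant along all of them. The same holds for vertical edges.

Suppose that $h$ is constant along one kind of edge. The $\mu$-image of such an edge has ends of equal height, and both coordinates of its vector are positive. By (S), $h$ is constant along the other kind of edge too. Then $h$ is constant and $G$ fixes $x_0$, contrary to hypothesis.

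So there is a closed coordinate quadrant $C\subset\mathbb R^2$ such that $h$ strictly increases along edges in the two directions bounding $C$. Put $s=\mu$ if $C$ is the first or third quadrant, and $s=\mu^{-1}$ otherwise. The linear part $B=A^{\pm1}$ of $s$ maps $C\setminus\{0\}$ into the interior of $C$. By (S), $s$ takes an increasing edge to a segment whose terminal end is higher than its initial end. So $s$ cannot reverse the order. This proves (i).

Let $e$ be an expanding eigenvector of $B$ in the interior of $C$, and let $e'$ be a contracting eigenvector. For a cone point $v$, let $\operatorname{St}(v)$ be the union of $v$ and all rays from $v$ in the directions $\pm e'$. The slope of $e'$ is irrational. So each open ray is a whole leaf of the linear foliation of $E$ parallel to $e'$, and distinct sets $\operatorname{St}(v)$ are disjoint.

**Step 2: monotonicity.** We prove the following claim.

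**(M)** If a segment runs from a point of $\operatorname{St}(v)$ to a point of $\operatorname{St}(v')$ and has vector $\alpha e+\alpha'e'$ with $\alpha>0$, then $h(v)<h(v')$.

Since $s$ preserves the order, we may first apply a large power of $s$. We may thus assume that the ends of the segment are at distance less than $1$ from $v$ and $v'$ along their rays. We may also assume that its vector lies in the interior of $C$, with both coordinates large in absolute value.

The segment then passes through squares $Q_1,\dots,Q_l$, where $l\ge4$ and both horizontal and vertical steps occur. The point $v$ is a corner of $Q_1$, and $v'$ is a corner of $Q_l$.

Let $Q_i^-$ and $Q_i^+$ be the corners of $Q_i$ of least and greatest height. Both $h(Q_i^-)$ and $h(Q_i^+)$ strictly increase with $i$. Choose $i$ so that the steps $Q_i\to Q_{i+1}\to Q_{i+2}$ are of different kinds. Then $Q_i^+$ and $Q_{i+2}^-$ are the same corner of $Q_{i+1}$. Hence
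$$h(v)\le h(Q_1^+)\le h(Q_i^+)=h(Q_{i+2}^-)\le h(Q_l^-)\le h(v').$$
Since $l\ge4$, either $i>1$ or $i+2<l$, so one of the inequalities is strict. This proves (M).

**Step 3: a wall and a homomorphism.** Put $\Gamma_0=NP$ and $V_0=\Gamma_0v_0$. All points of $V_0$ have height $x_0$. Let
$$Y=\bigcup_{v\in V_0}\big(\operatorname{St}(v)\setminus\{v\}\big)\subset E.$$
By (M), a segment parallel to $e$ meets $Y$ at most once. So a parallelogram in $E$ with sides parallel to $e$ and $e'$ meets $Y$ in at most one segment, which crosses it parallel to $e'$. Thus $Y$ is a properly embedded 1-manifold in $E$.

Since $E$ is simply connected, there is a locally constant function $\varphi:E\setminus Y\to\mathbb Z$ that increases by $1$ whenever a ray of $Y$ is crossed counterclockwise about its cone point. It is unique up to an additive constant. The group $\Gamma_0$ preserves $Y$ and this co-orientation. Hence
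$$\chi(g)=\varphi(gz)-\varphi(z)$$
is independent of $z$ and defines a homomorphism $\chi:\Gamma_0\to\mathbb Z$.

Next we describe $Y$ near an arbitrary cone point $v$. Take a small parallelogram centred at the image of $v$ in $\mathbb R^2$, with sides parallel to $e$ and $e'$. Consider the component of its preimage that contains $v$. The set $\operatorname{St}(v)$ cuts this component into half-parallelograms. Away from $\operatorname{St}(v)$, each of these meets $Y$ in at most one segment, at positive distance from $v$. Therefore, in any sector of finite angle at $v$, all points of $Y$ sufficiently near $v$ belong to $\operatorname{St}(v)$.

Apply this to $v_0$, taking $z$ near $v_0$ on a ray of direction $e$. The point $\mu z$ lies on the same ray. The circular arc from $z$ to $\lambda z$ crosses exactly two rays of $\operatorname{St}(v_0)$, both counterclockwise. So
$$\chi(\mu)=0,\qquad\chi(\lambda)=2.$$

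Now let $v\notin V_0$. Then $\varphi$ takes one common value near $v$ on all rays from $v$. Call this value $\varphi(v)$. For $g\in\Gamma_0$ we have
$$\varphi(gv)=\varphi(v)+\chi(g).\tag{4}$$

The group $N$ is generated by the elements $g\mu^m\lambda^ng^{-1}$ with $g\in\Gamma$. If $g\in\Gamma_0$, such an element has $\chi=2n$. If $g\notin\Gamma_0$, it fixes the cone point $gv_0\notin V_0$, so it has $\chi=0$ by (4). Therefore
$$\chi(N)\subset2n\mathbb Z.\tag{5}$$
Since $\chi(\lambda)=2$, this proves (ii).

**Step 4: low paths miss the wall.** Lift the path in (iii) to a path $\tilde w_0,\dots,\tilde w_l=\eta\tilde w_0$ in the Cayley graph of $\Gamma$, where $\eta\in\lambda^kN$. The cone points $p_i=\tilde w_iv_0$ have height less than $x_0$, so they are not in $V_0$. Consecutive ones are equal or are joined by an edge.

Such an edge misses $Y$. Indeed, if it met $Y$, then the subsegment from the intersection point to one of its ends would have positive $e$-component. By (M), that end would have height greater than $x_0$.

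Hence $\varphi(p_l)=\varphi(p_0)$, and (4) gives $\chi(\eta)=0$. By (5), $2k\equiv0\pmod{2n}$. This proves (iii). ∎

### Proof of Theorem (b)

Here $|m|>n\ge2$. Suppose that $M_A(m/n)$ has a taut foliation with at most one-sided branching, and that either the foliation is co-orientable or $\operatorname{tr}A$ is odd.

In both cases $a$ and $b$ preserve the orientation of $\Lambda$. In the second case this is because the image of $F$ in $H_1(X_A)$ is $\mathbb Z^2/(A-I)\mathbb Z^2$, which has odd order $\operatorname{tr}A-2$.

Suppose that $\mu$ reverses the orientation. Then $\Lambda\cong\mathbb R$. Since $\mu$ is a power of $\delta$, the core $\delta$ also reverses the orientation, so it fixes a point $x_0$. This contradicts Proposition 5(i).

Thus $G$ preserves the orientation. By Proposition 2 and Lemma 3, $\delta$ fixes a point $x_0$ comparable with $ax_0$ and $bx_0$. So Proposition 5 applies. By (ii), $\lambda\ne1$, and Lemma 4 with $g=\lambda$ writes $1$ as a sum of low integers. By (iii), each of these is divisible by $n$. This contradicts $n\ge2$. ∎

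## 6. Construction of ℝ-covered foliations

We now prove Theorem (a). The manifold $M_A(0)$ is a torus bundle, and its fibration is ℝ-covered. The other integral fillings are the Goodman–Fried surgeries on one orbit of the suspension flow of $A$. Fenley [F1] proved that such a surgery gives an Anosov flow with ℝ-covered weak stable foliation. This foliation is taut, and it is co-orientable because the eigenvalues of $A$ are positive.

The construction below does not need $A$ to have positive entries. Conjugation by a reflection changes the sign of $r$, so it suffices to treat $0<r<1$.

We use Roberts's pattern of fibres joined by product discs [R]. That foliations of this kind can be ℝ-covered when the monodromy reverses co-orientations is due to Zhao [Z2]. Here we instead make the arcs turn through a full circle in each period.

### The foliation

The eigenlines of $A$ cut $\mathbb R^2$ into four open *eigenquadrants*, each invariant under $A$. Choose primitive integer vectors $q_0,\dots,q_3$, one in each, in counterclockwise order. Put $q_4=Aq_0$, and subdivide each cone spanned by $q_i,q_{i+1}$ into unimodular cones. This gives vectors $u_0=q_0,u_1,\dots,u_d=Au_0$. Extend the sequence by $u_{j+d}=Au_j$. Then:

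- $\det(u_j,u_{j+1})=1$ for all $j$;
- any $d$ consecutive vectors $u_j$ visit all four eigenquadrants;
- each eigenray lies in the cone spanned by $u_j,u_{j+1}$ for exactly one $j\in\{0,\dots,d-1\}$.

The segments $[0,u_j]$ give properly embedded arcs in $\Sigma$, and consecutive arcs are disjoint. Thicken the $j$th arc to a rectangle $R_j$, swept out by the broken lines
$$0\ \longrightarrow\ \tfrac12u_j+(\sigma-\tfrac12)\xi_j\ \longrightarrow\ u_j,\qquad0\le\sigma\le1,$$
where $\det(u_j,\xi_j)>0$ and $\xi_{j+d}=A\xi_j$. Take $\xi_0,\dots,\xi_{d-1}$ small. Then each $R_j$ is embedded, $R_j\cap R_{j+1}=\emptyset$, and all pieces of its broken lines point into the eigenquadrant of $u_j$. We regard $\sigma$ as a function on $R_j$. It increases from right to left across the arc.

Fix $0<\kappa<1$. Let $f$ be the piecewise linear homeomorphism of $[-1,1]$ that interpolates linearly between the values
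$$f(-1)=-1,\qquad f(\kappa-1)=0,\qquad f(0)=1-\kappa,\qquad f(1)=1.$$
Its slopes are $\kappa^{-1},1,\kappa$, and $f(y)\ge y$. Foliate the *block* $R_j\times[j-1,j+1]$ by the graphs
$$z=j+(1-\sigma)y+\sigma f(y),\qquad y\in[-1,1].$$
Foliate the rest of $\Sigma\times\mathbb R$ horizontally.

The blocks are locally finite. Two of them can meet only along their top and bottom faces, which lie in leaves. We obtain a co-oriented foliation transverse to the vertical lines. It is invariant under $(p,z)\mapsto(Ap,z+d)$, so after rescaling $z$ it descends to $X_A$.

### The leaf space is a line

Consider a path in $\Sigma$ of one of the following two types, where $C$ is a closed eigenquadrant:

- a straight path with direction in $C$;
- a path in $\partial\Sigma$ that stays among the directions in $C$.

We claim that $z$ is bounded along any lift of this path to a leaf.

Suppose that $u_j$ lies in the eigenquadrant next to $C$ counterclockwise. A path of the first type crosses $R_j$ only with $\sigma$ decreasing, and a path of the second type misses $R_j$. So $z$ does not increase while the lift is in the $j$th block. Outside that block, the level $z=j$ lies locally in a leaf. Hence the lift cannot cross this level upward.

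Similarly, if $u_j$ lies in the eigenquadrant next to $C$ clockwise, then the lift cannot cross the level $z=j$ downward. Levels of both kinds occur in every period, which proves the claim. Being bounded, lifts exist over the whole path, from every initial point.

Every $p\in\Sigma$ has a neighbourhood $O$ whose points are reached from $p$ by a continuous family of concatenations of such paths. In the interior, use straight paths. At the boundary, use a short boundary arc followed by a radial path. Lifting these paths and their reverses identifies the foliation of $O\times\mathbb R$ with a product foliation.

So the foliation is a flat $\mathbb R$-bundle over $\Sigma$. In $\widetilde X_A=\widetilde\Sigma\times\mathbb R$, every leaf is therefore a graph over all of $\widetilde\Sigma$, and the leaf space is $\mathbb R$.

### The boundary slope

For $\theta\in\partial\Sigma\setminus(R_j\cup R_{j+1})$, give the interval $\{\theta\}\times[j,j+1]$ the measure $\kappa^{\nu_j(\theta)}dz$. Here $\nu_j(\theta)$ counts how many of the two inequalities
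$$\det(u_j,\theta)<0,\qquad\det(u_{j+1},\theta)>0$$
hold. The function $\nu_j$ is locally constant, so the measure is invariant where the foliation is horizontal.

The $j$th block meets $\partial\Sigma\times\mathbb R$ in two rectangles, near $\theta=u_j$ and near $\theta=-u_j$. Put $c=1$ for the first and $c=\kappa$ for the second. The densities on their vertical sides are:

| | $[j-1,j]$ | $[j,j+1]$ |
|---|---|---|
| $\sigma=0$ | $c$ | $\kappa c$ |
| $\sigma=1$ | $\kappa c$ | $c$ |

Since its slopes are $\kappa^{-1},1,\kappa$, the holonomy $f$ carries the first row to the second. So the foliation of $\partial X_A$ has an invariant transverse measure with full support and no atoms. Let $\omega\in H^1(\partial X_A;\mathbb R)$ be its class.

An eigendirection $\theta_0$ lies in no $R_j$, so
$$\omega(\mu)=\sum_{j=0}^{d-1}\kappa^{\nu_j(\theta_0)}=:p(\kappa).$$
We have $\nu_j(\theta_0)=0$ exactly when $\theta_0$ lies in the cone spanned by $u_j,u_{j+1}$. Hence $p$ is a polynomial with non-negative coefficients and $p(0)=1$.

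The circle $\partial\Sigma\times\{0\}$ runs along leaves except in the two rectangles of the $0$th block. Crossing one of these from $\sigma=0$ to $\sigma=1$ contributes $-c(1-\kappa)$, because $f^{-1}(0)=\kappa-1$. Going counterclockwise, we cross the rectangle at $u_0$ in this direction and the rectangle at $-u_0$ in the opposite direction. Thus
$$\omega(\lambda)=-(1-\kappa)+\kappa(1-\kappa)=-(1-\kappa)^2.$$

The ratio $(1-\kappa)^2/p(\kappa)$ tends to $1$ as $\kappa\to0$ and to $0$ as $\kappa\to1$. Given $m/n\in(0,1)$, we can therefore choose $\kappa$ so that $\omega(\mu^m\lambda^n)=0$.

### Filling

Each leaf of $\widetilde X_A$ meets the boundary plane stabilized by $P$ in exactly one line. The transverse measure therefore gives a coordinate on the leaf space in which each $g\in P$ acts as translation by $\omega(g)$.

It follows that $\mu^m\lambda^n$, and hence $N$, acts trivially on the leaf space. It also follows that all leaves in $\partial X_A$ are circles of slope $m/n$. Cap these circles with meridian discs to obtain a co-oriented foliation of $M_A(m/n)$. The core is a closed transversal meeting every leaf, so this foliation is taut.

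The projection from $\widetilde X_A$ to its leaf space descends to $\widetilde X_A/N$, which is the preimage of $X_A$ in the universal cover of $M_A(m/n)$. Extend it to be constant on each lifted meridian disc. The result is a continuous open map onto $\mathbb R$ whose fibres are exactly the leaves. So the foliation is ℝ-covered, and Theorem (a) is proved. ∎

**Remark.** For $0<|r|<1$, the element $\mu$ acts on this leaf space as a non-trivial translation, and the whole group preserves the orientation. So neither $\mu$ nor the core is generalized torsion. Thus the range in Proposition 2 is sharp. This also gives a negative answer to the first part of [IMT, Question 6.2], which asks whether the meridian of a non-trivial knot is generalized torsion in every surgery with $r\ne0,\infty$.
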